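\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathcal{F}}
\def\HH{\mathcal{H}}
\def\E{\mathcal{E}}
\def\id{\mathrm{Id}}

\title{Stability Results for Foliations of Complex Threefolds by Compact Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The periodic orbit problem asks whether the leaves of a foliation of a compact manifold have bounded volume as soon as all of them are compact. For holomorphic foliations this is known on K\"ahler manifolds and in codimension one. The first case beyond these is that of curves in a non--K\"ahler threefold.

We prove that a holomorphic foliation of any compact complex threefold by compact curves of positive genus has leaves of bounded area. Near a hypothetical unstable leaf, area is measured by the periods of a connection form, and we show that the flux which could make these periods grow must vanish. For foliations with rational leaves we reach the same conclusion under the assumption that the unstable leaves lie in a hypersurface.
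\end{abstract}

\section{Introduction}

A foliation with compact leaves looks much like a fibration, but its leaf space may fail to be Hausdorff. Reeb and Haefliger asked whether this can happen on a compact manifold. Sullivan and Thurston showed that it can, in the smooth and real analytic categories \cite{Su}. The holomorphic version of the question was taken up by Holmann \cite{Ho1,Ho2}. This paper concerns complex dimension three.

Let $X$ be a compact connected complex manifold with a Hermitian metric.

\begin{definition}
A {\em compact foliation by curves} is a non--singular holomorphic foliation $\F$ of $X$ whose leaves are compact Riemann surfaces. We write $K$ for the cotangent line bundle of the leaves.
\end{definition}

\begin{definition}
A leaf is {\em stable} if its holonomy group is finite. The union $B$ of the other leaves is the {\em unstable set}, and $\F$ is {\em stable} if $B=\emptyset$.
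\end{definition}

Stability is equivalent to a uniform bound on the area of the leaves, and to the leaf space being Hausdorff \cite{Ep2}. The leaf space is then a complex orbifold.

Our approach comes from von Bergmann's work on $\HH$--holomorphic maps \cite{vB}. For such maps into a circle bundle, with bounded energy, compactness is decided by the periods of the pulled back connection form. In a connected family these periods change by the flux of the curvature. They can therefore become unbounded \cite[Theorem 2.9]{vB}, but compactness holds whenever topology forces the flux to vanish \cite[Theorem 4.2]{vB}. We use this principle, though none of the analytic results of \cite{vB}.

The circle bundle is replaced here by a neighborhood of $B$. We show that $B$ would have to be a surface fibered by elliptic curves, so that its neighborhood is approximately a torus bundle. The nearby leaves are almost vertical. If the bundle has a flat connection away from $B$, their periods are constant and their area is bounded (Theorem \ref{thm:periods}). The main work is to produce this flat connection, in the form of a cohomology class, from the holonomy of the unstable leaves.

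\section{Main Results}

We first recall what is known. Smooth compact foliations of compact manifolds are stable in real codimension two \cite{Ep1,EMS,Vo}, and can be unstable in real codimension three \cite{EV}. Curves in a threefold have real codimension four, as do the examples in \cite{Su}.

Compact holomorphic foliations are stable on K\"ahler manifolds \cite{EMS,Ho2,Pe}, in complex codimension one \cite{Ka}, and when they are generated by a holomorphic flow on a compact space \cite{Ho1}. Ivashkovich \cite{Iv} proved stability for foliations by curves that admit a plurinegative taming form. In the other direction, M\"uller \cite{Mu} found an unstable periodic holomorphic flow on a non--compact threefold.

Recently Rib\'on \cite{Ri} obtained semi--local results from the structure of groups of germs with finite orbits. The preprint \cite{GS} constrains hypothetical counterexamples of complex codimension two, and exhibits in them a set of leaves with vanishing Euler characteristic. For curves this leaves the elliptic case, which is the heart of the present paper. Our proofs do not depend on \cite{Ri,GS}, but Lemmas \ref{lem:structure} and \ref{lem:tori} overlap with the conclusions of that work.

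\begin{theorem}\label{thm:main}
Let $\F$ be a compact foliation by curves on a compact complex threefold. If no leaf is rational, then $\F$ is stable.
\end{theorem}

No assumption is made on the metric or the algebraic dimension of the threefold. The theorem is the combination of the following two. The first holds in every dimension.

\begin{theorem}\label{thm:section}
Let $\F$ be a compact foliation by curves on $X$ without rational leaves. Then a positive power of $K$ has a non--zero holomorphic section that vanishes on $B$. In particular, $\F$ is stable if $X$ contains no hypersurface.
\end{theorem}

\begin{theorem}\label{thm:hypersurface}
Let $\F$ be a compact foliation by curves on a compact complex threefold. If $B$ is contained in a proper analytic subset, then $B$ is empty.
\end{theorem}

Theorem \ref{thm:hypersurface} allows rational leaves, but we have not been able to verify its hypothesis for them. Thus one case in dimension three is not settled here: the one in which the general leaf is rational and $B$ lies in no proper analytic subset.

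\section{The Unstable Set}

In this section we prove Theorem \ref{thm:section} and describe $B$. A {\em transversal} $T$ is always a small ball, relatively compact in the transversal of a flow box. A leaf meets $T$ in a finite set, so no holonomy map has an infinite orbit in $T$. We write $\hat L$ for the holonomy cover of a leaf $L$.

By Reeb's local stability theorem, a stable leaf has arbitrarily small saturated neighborhoods consisting of stable leaves. Their holonomy covers form a proper holomorphic submersion over a transversal. Hence $B$ is closed, and the saturation of a compact subset of $X\setminus B$ is compact. The following facts are also standard.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(i)]
\item Leaves with trivial holonomy are dense. The set $B$ disconnects no connected open set, and locally bounded holomorphic functions extend across $B$.
\item Let $T$ be a transversal through $x\in B$, and let $n\ge1$. Every leaf with trivial holonomy that passes close enough to $x$ meets $T$ in at least $n$ points.
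\item If $B_0$ is open and closed in $B$, every neighborhood of $B_0$ contains a saturated open neighborhood.
\end{enumerate}
\end{lemma}

\begin{proof}
The points of $T$ with non--trivial holonomy lie in the fixed sets of countably many holomorphic maps that are nowhere locally the identity. So they form a pluripolar set, and (i) follows from the removability of closed pluripolar sets \cite[I.5]{De}.

For (ii), represent $n$ distinct holonomy germs $h_1,\dots,h_n$ on a connected neighborhood of $x$. If $h_a(y)=h_b(y)$ at a point with trivial holonomy, then $h_a=h_b$ near $y$, and so $a=b$.

For (iii), take a neighborhood whose boundary misses $B$ and remove the saturation of its boundary.
\end{proof}

By (i), the holonomy covers of all stable leaves have the same genus $g$. If no leaf is rational, then $g\ge1$.

\begin{proof}[Proof of Theorem \ref{thm:section}]
Apply Lemma \ref{lem:forms} of the appendix to the holonomy covers of the stable leaves, taking one of them as $\Sigma_0$. By naturality the sections $\sigma_{\hat L}$ descend to the leaves. They form a non--zero holomorphic section $\sigma$ of $K^n$ on $X\setminus B$, with
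\begin{equation}\label{eq:area}
\int_{\hat L}|\sigma|^{2/n}\le C .
\end{equation}
Plaques lift injectively to holonomy covers, so $\sigma$ is bounded and extends to $X$. If $\sigma(x)\ne0$, all plaques through a small transversal at $x$ contribute at least a fixed amount to (\ref{eq:area}). By Lemma \ref{lem:basic}(ii), $x\notin B$.
\end{proof}

For $g=1$ we always take $n=12$ and
\begin{equation}\label{eq:delta}
\sigma_\Sigma=\Delta(\tau)\,dz^{12}\qquad\mbox{on }\Sigma=\C/(\Z+\tau\Z),
\end{equation}
where $\Delta$ is the modular discriminant. Then the zero set of $\sigma$ is exactly $B$. The metric $|\sigma|^{1/6}$ on $\hat L$ is flat, and its area, the {\em $\sigma$--area}, is $|\Delta(\tau)|^{1/6}\,\mathrm{Im}\,\tau$.

\begin{lemma}\label{lem:structure}
Under the hypotheses of Theorem \ref{thm:hypersurface}, $B$ is empty or a hypersurface. The holonomy group of each leaf in $B$ acts on the curve germ $B\cap T$ through a finite group.
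\end{lemma}

\begin{proof}
Let $Z$ be the union of the leaves contained in the given analytic set. It contains $B$. It is analytic, being cut out locally by all leafwise derivatives of the defining functions.

The holonomy group of a leaf $L\subset Z$ is finitely generated and permutes the branches of the germ $Z\cap T$. A germ of biholomorphism of $(\C,0)$ with finite orbits has finite order \cite{MM}. A finitely generated torsion group of such germs is finite, since the derivative embeds it in $\C^*$. Applying this to the normalized branches gives a subgroup of finite index that fixes $Z\cap T$ pointwise.

If $L\subset B$, this subgroup is infinite. By analytic continuation along $Z\cap T$, it embeds in the holonomy group of each nearby leaf of $Z$. Thus $B$ is open and closed in $Z$.

It remains to exclude a component of $B$ consisting of one leaf $L$. By Lemma \ref{lem:basic}(iii), nearby leaves would cover $L$ under a tubular projection. The degree of their holonomy covers over $L$ is locally constant, hence constant, on a connected punctured neighborhood. This contradicts Lemma \ref{lem:basic}(ii).
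\end{proof}

It follows that the leaves of $B$ near a leaf $L\subset B$ stay near $L$ and are finite unramified covers of it. Call $L\subset B$ {\em regular} if $B\cap T$ is smooth and is fixed pointwise by the holonomy of $L$. All but finitely many leaves of $B$ are regular.

\section{Periods and Stability}\label{sec:periods}

For the rest of the proof, assume the hypotheses of Theorem \ref{thm:hypersurface} and suppose that the unstable set is not empty. From now on $B$ denotes one of its connected components. We write $U$ for a connected open neighborhood of $B$ that meets no other component. We shrink $U$ freely. It can be chosen saturated, or chosen to deformation retract onto $B$ \cite{Lo}.

The first lemma is a version of the homological criterion of \cite{EMS}. The form in it may be singular along $B$.

\begin{lemma}\label{lem:taming}
Let $\E$ be an oriented flat real line bundle on $U$, with trivial monodromy along every leaf contained in $U$. There is no closed $\E$--valued 2--form $\Omega$ on $U\setminus B$ whose restriction to $\F$ extends smoothly to $U$ and has positive integral over every leaf of $B$.
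\end{lemma}

\begin{proof}
Suppose $\Omega$ exists. For each leaf $L\subset B$ choose an $\E$--valued 1--form $\beta_L$ on $U$ such that $\Omega+d\beta_L$ is pointwise positive on $L$. It is then positive on the nearby leaves of $B$. Finitely many such saturated open sets cover $B$. Let $\beta_i$ be the corresponding forms.

There are smooth functions $\rho_i$ on $U$ whose restrictions to $B$ are constant on leaves and form a subordinate partition of unity. To obtain them, average a bump function on $B\cap T$ over the finite group of Lemma \ref{lem:structure} and extend it along the leaves of $B$. The result is locally, hence globally, the restriction of a smooth function. Then normalize.

On a leaf of $B$ we have $\Omega+d\sum\rho_i\beta_i=\sum\rho_i(\Omega+d\beta_i)>0$. So we may assume that $U$ is saturated and that $\Omega|_\F$ dominates a positive multiple of the area form, with respect to some metric on $\E$. By Stokes' theorem and Reeb stability,
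\[
y\longmapsto\int_{\hat L_y}\Omega\in\E_y
\]
is a parallel section on $U\setminus B$, where $L_y$ is the leaf through $y$. It extends across $B$ by Lemma \ref{lem:basic}(i). Thus the area of the leaves is bounded near $B$, contradicting Lemma \ref{lem:basic}(ii).
\end{proof}

\begin{lemma}\label{lem:tori}
Every leaf of $B$ is a torus, and $g=1$.
\end{lemma}

\begin{proof}
The sign of the Euler characteristic is locally constant on $B$, hence constant. It is not positive, because a sphere has no holonomy. It is not negative, by Lemma \ref{lem:taming} applied to a Chern form of $K$.

Formula (\ref{eq:delta}), applied to the regular leaves themselves, gives a continuous nowhere vanishing section of $K^{12}$ on their union. Approach a non--regular leaf $L$ along a branch of $B\cap T$. The section converges to the one given by (\ref{eq:delta}) on a finite cover of $L$, which is a non--zero constant multiple of $\sigma_L$. Multiplying by nowhere vanishing continuous functions along these finitely many families of leaves, we make all the constants equal to one.

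Hence $K^{12}$ is topologically trivial on $B$, and so on a neighborhood of $B$. That neighborhood contains a leaf with trivial holonomy, which gives $2g-2=0$.
\end{proof}

We now have the section $\sigma$ of $K^{12}$, whose zero set in $U$ is $B$.

\subsection{Vertical Loops}

Let $L\subset B$ be a leaf, $T$ a transversal, and $u$ a reduced equation of $B\cap T$. Write $h_\lambda$ for the holonomy of $\lambda\in\pi_1(L)=H_1(L;\Z)$.

\begin{lemma}\label{lem:unipotent}
There is a subgroup $\Lambda\subset H_1(L;\Z)$ of finite index such that, for all $\lambda\in\Lambda$,
\begin{equation}\label{eq:unipotent}
h_\lambda=\id+O(u),\qquad u\circ h_\lambda=u+O(u^2).
\end{equation}
\end{lemma}

\begin{proof}
First let $L$ be regular. In coordinates $(u,s)$ we have $h_\lambda=(c_\lambda(s)u+O(u^2),\,s+O(u))$. If $|c_\lambda(s)|\ne1$, the stable manifold theorem gives an infinite orbit of $h_\lambda$ or of its inverse. So $c_\lambda$ is a constant of modulus one.

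Let $k$ be the order of $\sigma$ along $B$ near $L$, and continue $u$ as a first integral along the universal cover $\C$ of $L$. There $\sigma/u^k$ restricts to $\psi(z)\,dz^{12}$, where $\psi$ is entire and nowhere zero. Translation by $\lambda$ multiplies $\psi$ by $c_\lambda^{\pm k}$. By Liouville's theorem $\psi$ is constant, and $c_\lambda^k=1$.

For general $L$, take the subgroup fixing $B\cap T$ pointwise. Its elements lift to loops in the nearby regular leaves. After multiplying it by the orders of $\sigma$ along the branches, the unit $(u\circ h_\lambda)/u$ equals one on $B\cap T$.
\end{proof}

The coverings between nearby leaves of $B$ identify their rational homology. So the oriented planes $H_1(L;\R)$ form a flat bundle $\HH$ on $B$, trivial along each leaf. We extend it to $U$.

Call a path in $T$ starting at $y\notin B$ {\em short} if it stays within distance $O(|u(y)|)$ of $y$, and $u=u(y)+O(|u(y)|^2)$ along it. This notion is independent of the coordinates and of $u$, and is preserved by holonomy. By Taylor's formula, linear interpolation between short paths gives short paths. These avoid $B$ when $y$ is close to $B$. By (\ref{eq:unipotent}), the segment from $y$ to $h_\lambda(y)$ is short.

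For $\lambda\in\Lambda$, the {\em vertical loop} $\gamma_\lambda(y)$ follows the leaf of $y$ along $\lambda$ to $h_\lambda(y)$, and returns by a short path. By the preceding remarks its class in $\pi_1(U\setminus B,y)$ is well defined, depends homomorphically on $\lambda$, and varies continuously with $y$. It is unchanged if $L$ is replaced by a nearby leaf of $B$.

\begin{definition}
The {\em vertical period} of a class $a\in H^1(U\setminus B;\HH)$ is the parallel endomorphism of $\HH$, defined near $B$, that sends $\lambda$ to the value of $a$ on $\gamma_\lambda(y)$.
\end{definition}

The same definition applies to complexified or constant coefficients. It also applies on a finite cover of $U\setminus B$, using multiples of $\lambda$ whose vertical loops lift to closed loops.

A class with vertical period $\id$ plays the role of a flat connection. Such a class bounds the area of the leaves, which is impossible near $B$.

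\begin{theorem}\label{thm:periods}
Suppose that $\det\HH$ has trivial monodromy along the leaves near $B$. Then no class in $H^1(U\setminus B;\HH)$ has vertical period $\id$.
\end{theorem}

\begin{proof}
Let the closed form $\alpha_0$ represent such a class. Take a locally finite cover of $U$ by small flow boxes $V$. The group $H^1(V\setminus B;\R)$ is spanned by the forms $d\arg u_i$, where the first integrals $u_i$ define the branches of $B\cap V$. Thus
\[
\alpha_0=\sum_i c_i\,d\arg u_i+df_V\qquad\mbox{on }V\setminus B,
\]
with constants $c_i\in\HH$. These constants are determined by the periods on meridians, and two equations of a branch differ by a unit. Hence $f_V-f_{V'}$ extends smoothly across $B$.

With a partition of unity put $\alpha=\alpha_0-d\sum\rho_Vf_V$. Locally $\alpha$ is the sum of $\sum c_i\,d\arg u_i$ and a smooth closed form. The first summand vanishes on $\F$, so $\alpha|_\F$ extends smoothly to $U$.

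Let $y$ tend to a regular leaf $L$. The integral of $\alpha$ over the short part of $\gamma_\lambda(y)$ tends to zero. Therefore the closed form $\alpha|_L$ has periods $\int_\lambda\alpha=\lambda$. The closed $\det\HH$--valued form $\Omega=\frac12\alpha\wedge\alpha$ then satisfies
\[
\int_L\Omega=[L]\in H_2(L;\R)=\det\HH .
\]
By continuity this holds for the non--regular leaves too, since passing to a cover multiplies both sides by its degree. This contradicts Lemma \ref{lem:taming}.
\end{proof}

\section{Vanishing of the Flux}

We now construct the class excluded by Theorem \ref{thm:periods}. As is usual in the study of finite orbits (compare \cite{Ri}), we replace the holonomy by its formal logarithm.

By (\ref{eq:unipotent}), the operator $h_\lambda^*-1$ maps each ideal $(u^n)$ into $(u^{n+1})$. So the series
\[
\xi_\lambda=\log h_\lambda^*=\sum_{n\ge1}\frac{(-1)^{n+1}}{n}(h_\lambda^*-1)^n
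\]
is finite modulo every power of $u$. It defines a formal vector field along $B\cap T$, with $\xi_\lambda=O(u)$, $\xi_\lambda(u)=O(u^2)$ and $\exp\xi_\lambda=h_\lambda^*$.

The fields $\xi_\lambda$ commute and are additive in $\lambda$. We extend them linearly to $\HH$. They are compatible with holonomy and with passage to nearby leaves of $B$. For $\lambda\in\Lambda$, the germ $h_\lambda$ is the identity if $\xi_\lambda=0$ and has infinite order otherwise. Since $L$ is unstable, not all $\xi_\lambda$ vanish.

We use the following result of \cite{LRRS}. Let $h$ be a germ of biholomorphism of $(\C^2,0)$ preserving an irreducible formal curve $\Gamma$. If the multiplier of $h|_\Gamma$ is a root of unity and $h|_\Gamma$ has infinite order, then $h$ has a non--constant orbit converging to $0$.

\begin{lemma}\label{lem:curves}
Let $\lambda\in\Lambda$ with $h_\lambda\ne\id$. An irreducible formal curve at a point of $B\cap T$ that is preserved by a non--zero power of $h_\lambda$ is a branch of $B\cap T$.
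\end{lemma}

\begin{proof}
The derivative of $h_\lambda$ is unipotent, so the multiplier on the curve is a root of unity. There are no infinite orbits, so by \cite{LRRS} some non--zero power of $h_\lambda$ fixes the curve pointwise. The curve is then a branch of an analytic fixed set. Its points have holonomy of infinite order, so they lie in $B$.
\end{proof}

For a basis $\lambda_1,\lambda_2$ of $\Lambda$, write $\xi_{\lambda_1}\wedge\xi_{\lambda_2}=D\,\partial_1\wedge\partial_2$ in coordinates on $T$. Suppose the Taylor series of $D$ vanishes at some point of $B$. Then $D$ vanishes modulo every power of $u$ along the branches through that point. So there are two cases:
\begin{enumerate}[(I)]
\item the Taylor series of $D$ is non--zero at every point of $B$;
\item $D=0$ along $B\cap T$ for some regular leaf.
\end{enumerate}

\subsection{Independent Generators}

\begin{lemma}\label{lem:independent}
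In case (I), after shrinking $U$, there is a class with vertical period $\id$, and $\det\HH$ has trivial monodromy along the leaves in $U$.
\end{lemma}

\begin{proof}
The ideal $(D)$ is invariant under holonomy. By Lemma \ref{lem:curves} its irreducible factors define branches of $B$. So $D$ divides $u^M$ at every point, where $M$ is the largest order of $D$ along an irreducible component of $B$.

Fix $N$ much larger than $M$ and the orders of $\sigma$. Cover $B$ by finitely many small flow boxes. In each choose holomorphic vector fields $\xi^i_\lambda$ on the transversal, linear in $\lambda$, that agree with $\xi_\lambda$ modulo $u^N$. Their determinant is a unit times $D$, so it also divides $u^M$.

Let $\omega^i$ be the dual coframe. It is the $\HH\otimes\C$--valued meromorphic 1--form that vanishes on $\F$ and satisfies $\omega^i(\xi^i_\lambda)=\lambda$. The form $u^M\omega^i$ is holomorphic. Since the $\xi_\lambda$ commute,
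\[
\omega^i-\omega^{i'}=O(u^{N-2M}),\qquad d\omega^i=O(u^{N-2M-1}).
\]
With a partition of unity set $\omega=\sum\rho_i\omega^i$. Then $d\omega$ extends smoothly to $U$ and vanishes at all points of $B$.

Let $U$ retract onto $B$. We compute the cohomology of $B$ with a semianalytic triangulation, on whose simplices Stokes' theorem holds \cite{Lo,He}. The class of $d\omega$ is zero, so $d\omega=d\beta$ with $\beta$ smooth on $U$. The form $\beta$ defines a cocycle on $B$. After subtracting a closed form we may assume that this cocycle is exact.

We evaluate the closed form $\beta-\omega$ on $\gamma_\lambda(y)$ as $y$ tends to a regular leaf. The integral of $\beta$ tends to zero, and $\omega$ vanishes on the leafwise part of the loop. As a short path from $y$ to $h_\lambda(y)$, use the time one flow line of $\xi^i_\lambda$, followed by a segment of length $O(|u|^N)$. The integral of $\omega$ over this path is $\lambda+o(1)$, and the loop traverses it backwards. So the real part of $[\beta-\omega]$ has vertical period $\id$.

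Next we show that the $j$--invariant of the holonomy covers is constant. Near a regular point of $B$, where $\sigma$ has order $k$, a plaque has $\sigma$--area at least $c|u|^{k/6}$. For $\tau$ in the standard fundamental domain this gives
\[
c|u|^{k/6}\le|\Delta(\tau)|^{1/6}\,\mathrm{Im}\,\tau\le C|\Delta(\tau)|^{1/12}.
\]
Hence $|j|\le C|u|^{-2k}$, and $j$ is meromorphic on $T$. It is invariant under holonomy, so $\xi_\lambda(j)=0$ for all $\lambda$. Since $D\ne0$, $j$ is constant on $T$, and therefore on all stable leaves.

Consequently the flat tori $(\hat L,|\sigma|^{1/6})$ form a locally constant family. Fix $R$ such that their closed geodesics of length at most $R$ generate the fundamental group. Let $\chi$ be the monodromy character of $\det\HH$. The finite set of values of $\log\chi$ on these geodesics is locally constant in the leaf. So it is constant on $U\setminus B$, once $U$ is chosen connected and saturated.

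Let $N_\F$ be the normal bundle of $\F$, with its flat leafwise connection $\nabla$. Consider the section
\[
\nu=\sum\rho_i\,\xi^i_{\lambda_1}\wedge\xi^i_{\lambda_2}\otimes(\lambda_1\wedge\lambda_2)^{-1}
\]
of $\det N_\F\otimes(\det\HH)^{-1}$. The local sections being averaged are parallel, and their ratios are $1+O(u^{N-M})$. Thus $\nabla\nu/\nu=O(|u|^{N-M})=o(|\sigma|^{1/12})$ near $B$. The bundle $N_\F$ has no monodromy on $\hat L$. So for each of the geodesics $\gamma$ above,
\[
|\log\chi(\gamma)|\le\int_\gamma|\nabla\nu/\nu|\le R\cdot o(1)
\]
as the leaf approaches $B$. Hence $\chi$ is trivial on $\hat L$. It takes positive values, so it is trivial on $L$ as well.
\end{proof}

\subsection{Proportional Generators}

Assume case (II), and work at a regular leaf $L$ where $D=0$. Choose a basis $\lambda_1,\lambda_2$ of $\Lambda$ such that $\xi_{\lambda_1}=u^m\eta$ has the least order of vanishing along $B$. Here $m\ge1$.

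The field $\eta$ is tangent to $B\cap T$. Otherwise it would have a transverse formal integral curve, contrary to Lemma \ref{lem:curves}. After moving $L$ slightly, $\eta$ does not vanish at the origin. Solving linear differential equations order by order in $u$, we find a first integral of $\eta$ that defines $B$, and then formal coordinates in which $\xi_{\lambda_1}=u^m\partial_s$. Their coefficients are holomorphic on a common disc in $B\cap T$.

The field $\xi_{\lambda_2}$ is proportional to $\xi_{\lambda_1}$ and commutes with it. So $\xi_{\lambda_2}=\varphi(u)u^m\partial_s$ with $\varphi\in\C[[u]]$. Put $h_a=h_{\lambda_a}$. For every $N$, truncation gives holomorphic coordinates with
\begin{equation}\label{eq:normal}
h_1=(u,\,s+u^m)+O(u^N),\qquad h_2=(u,\,s+\varphi(u)u^m)+O(u^N).
\end{equation}
When we evaluate $\varphi$, we mean its truncation.

\begin{lemma}\label{lem:nonreal}
The number $\varphi(0)$ is not real.
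\end{lemma}

\begin{proof}
Let $k$ be the order of $\sigma$ along $B\cap T$. As before, the plaque through $(u,s)$ has $\sigma$--area at least $c|u|^{k/6}$.

Suppose first that $\varphi$ is a rational constant. Then $h_\lambda=\id$ for some $\lambda\ne0$, and $\lambda$ lifts to a closed loop in the holonomy cover $\hat L'$ of the leaf through $(u,0)$. By the proof of Lemma \ref{lem:unipotent}, $\sigma/u^k$ restricts on $L$ to a non--zero constant multiple of $dz^{12}$. So the period of $\sigma^{1/12}$ on this loop is non--zero and of size $O(|u|^{k/12})$.

For $\tau$ in the fundamental domain, the shortest period has length $\ell=|\Delta(\tau)|^{1/12}$, and $\mathrm{Im}\,\tau=O(\log(1/\ell))$ as $\ell\to0$. Hence the $\sigma$--area of $\hat L'$ is
\[
\ell^2\,\mathrm{Im}\,\tau=O\big(|u|^{k/6}\log(1/|u|)\big).
\]
But by (\ref{eq:normal}) with $N=m+3$, the first $c/|u|$ iterates of $(u,0)$ under $h_1$ are distinct points of $T$ with first coordinate comparable to $u$. So the $\sigma$--area is at least $c|u|^{k/6-1}$, a contradiction.

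Now suppose that $\varphi(0)$ is real and $\varphi$ is not a rational constant. If $\varphi$ is not constant, let $r$ be the order of $\varphi-\varphi(0)$. Otherwise put $r=0$. Fix $M>\max(r,k/6)$ and $N>m+3M$. We claim that there are coprime integers $p,q$, with $q$ arbitrarily large, and a number $u_0$ with
\[
|u_0|\asymp q^{-1/M},\qquad\varphi(u_0)\in\R,\qquad|\varphi(u_0)-p/q|\le q^{-2}.
\]
For an irrational constant this is Dirichlet's theorem. Otherwise take $q$ prime, choose $p$ prime to $q$ with $|p/q-\varphi(0)|\asymp q^{-r/M}$, and solve $\varphi(u_0)=p/q$.

Let $t_b$ be the fractional part of $b\varphi(u_0)$. For $0\le b\le q/2$ these numbers are at least $1/(2q)$ apart. Put $x_0=(u_0,0)$ and $x_{b+1}=h_1^{a_b}h_2(x_b)$, where $a_b=t_{b+1}-t_b-\varphi(u_0)$ is a bounded integer. By (\ref{eq:normal}) and induction, the first coordinate of $x_b$ is $u_0+O(b|u_0|^N)$, and
\[
x_b=(u_0,\,t_bu_0^m)+O(q^2|u_0|^N).
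\]
The error is $o(|u_0|^m/q)$, so the points $x_b$ are distinct. They lie on one leaf, whose $\sigma$--area is then at least $c|u_0|^{k/6-M}$. This contradicts (\ref{eq:area}).
\end{proof}

\begin{lemma}\label{lem:proportional}
In case (II), after shrinking $U$, there is a class with vertical period $\id$, and $\det\HH$ is trivial.
\end{lemma}

\begin{proof}
We first construct a transversal to $\F$ that contains vertical loops. Pass to the finite cover of a tubular neighborhood of $L$ given by $\Lambda$, and regard $\Lambda$ as a lattice in $\C$. Near its core this cover is smoothly the suspension of the holonomy. It has local coordinates $(z,x)\in\C\times T$, with leaves $x=\mathrm{const}$ and identifications $(z+\lambda,x)\sim(z,h_\lambda x)$.

Let $A:\C\to\C$ be the real linear map with $A\lambda_1=1$ and $A\lambda_2=\varphi(0)$. It is invertible by Lemma \ref{lem:nonreal}. By (\ref{eq:normal}), the function $s+u^mAz$ is invariant under the identifications up to $O(u^{m+1})$, and $u$ is invariant up to $O(u^2)$. A partition of unity on $\C/\Lambda$ gives global smooth functions
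\[
\tilde s=s+u^mAz+O(u^{m+1}),\qquad\tilde u=u+O(u^2),
\]
where the leafwise derivatives of the errors obey the same bounds.

The leafwise differential of $\tilde s$ is $u^mA+O(u^{m+1})$, which is invertible for small $u\ne0$. So for small $\varepsilon$ the compact real 4--manifold
\[
W=\{\tilde s=0,\ |\tilde u|\le\varepsilon\}\cong\C/\Lambda\times\{|\tilde u|\le\varepsilon\}
\]
is immersed in $X$, meets $B$ only where $\tilde u=0$, and is transverse to $\F$ elsewhere.

Choose $U$ saturated and disjoint from the image of $\partial W$. Let $W'$ be the component of the preimage of $U\setminus B$ in $W$ that contains the points with small $\tilde u\ne0$. The holonomy covers of the leaves through the points of $W'$ form a torus bundle $\tilde U\to W'$. The natural map
\[
e:\tilde U\to U\setminus B
\]
is a local diffeomorphism, by transversality. It is proper, because compact subsets of $U\setminus B$ have compact saturation and $W$ is compact. Hence $e$ is a finite covering.

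The projection $\tilde U\to W'\to\C/\Lambda$ pulls $[dz]$ back to a class $b\in H^1(\tilde U;\C)$. Near $B$ the vertical loop $\gamma_\lambda$ is homotopic to the loop $\lambda\times\{\mathrm{pt}\}$ in $W'$, since both project to $\lambda$ and $\arg\tilde u$ is almost constant along both. The latter loop lifts to $\tilde U$ by the section of base points. So the vertical period $\Pi:e^*\HH\to\C$ of $b$ is a real isomorphism at these points.

Shrink $U$ so that $\Pi$ is defined everywhere, and keep the component of $\tilde U$ containing these points. Being parallel, $\Pi$ is an isomorphism on all of it. Thus $\HH$ has finite monodromy, and the oriented line bundle $\det\HH$ is trivial. The class $\Pi^{-1}b\in H^1(\tilde U;e^*\HH)$ has vertical period $\id$. So does its average over the sheets of $e$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:hypersurface} and \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:hypersurface}]
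If the unstable set is not empty, choose a component as in Section \ref{sec:periods}. In case (I) apply Lemma \ref{lem:independent}, and in case (II) apply Lemma \ref{lem:proportional}. Either conclusion contradicts Theorem \ref{thm:periods}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:section} the unstable set lies in a proper analytic subset. By Theorem \ref{thm:hypersurface} it is empty.
\end{proof}

\appendix

\section{Holomorphic 1--Forms}

The section $\sigma$ is the classical combination of a Wronskian and a modular form. We need bounds for it that do not depend on the complex structure.

\begin{lemma}\label{lem:forms}
Let $\Sigma_0$ be a compact Riemann surface of genus $g\ge1$. There are $n\ge1$, $C>0$, and for each compact Riemann surface $\Sigma$ of genus $g$ a section $\sigma_\Sigma\in H^0(\Sigma,K_\Sigma^n)$, such that:
\begin{enumerate}[(i)]
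\item $\sigma_\Sigma$ is natural under isomorphisms and holomorphic in families, and $\sigma_{\Sigma_0}\ne0$;
\item $|\sigma_\Sigma/dz^n|\le C$ at the center of every holomorphically embedded unit disc;
\item $\int_\Sigma|\sigma_\Sigma|^{2/n}\le C$.
\end{enumerate}
For $g=1$ one may take (\ref{eq:delta}).
\end{lemma}

\begin{proof}
Choose a Siegel cusp form $\Phi$ for $\mathrm{Sp}(2g,\Z)$, of some weight $w$, that does not vanish at the period matrix of $\Sigma_0$. Such a form exists by projectivity of the Satake compactification, and $|\Phi(\tau)|\det(\mathrm{Im}\,\tau)^{w/2}$ is bounded \cite{Fr}. For $g=1$ take $\Phi=\Delta$.

Let $\mathcal W$ be the Wronskian of a normalized basis of holomorphic 1--forms with period matrix $\tau$. It is a non--zero section of $K_\Sigma^d$, where $d=g(g+1)/2$. Set $n=wd$ and
\[
\sigma_\Sigma=\Phi(\tau)\,\mathcal W^w.
\]
Under a change of symplectic basis the two factors of automorphy cancel, which gives (i).

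The Gram matrix of the normalized basis is $\mathrm{Im}\,\tau$. Hence $|\sigma_\Sigma|\le C|\mathcal W_0|^w$, where $\mathcal W_0$ is the Wronskian of an $L^2$--orthonormal basis $f_1dz,\dots,f_gdz$. Cauchy's estimates now give (ii).

For (iii), put $f=(f_1,\dots,f_g)$, $F_0=1$ and $F_a=|f\wedge f'\wedge\dots\wedge f^{(a-1)}|^2$. Define the densities
\[
\mu_0=F_1,\qquad\mu_a=\frac{F_{a-1}F_{a+1}}{F_a^2}=\partial_z\partial_{\bar z}\log F_a\quad(1\le a<g).
\]
The mass of $\mu_0$ is $g$. The mass of $\mu_a$ is $\pi$ times the degree of the corresponding associated curve \cite[Chapter 2.4]{GH}, so it is at most $\pi a(a+1)(g-1)$. Finally,
\[
|\mathcal W_0|^2=F_g=\prod_{a=0}^{g-1}\mu_a^{\,g-a}.
\]
The exponents add up to $d$, so H\"older's inequality bounds $\int_\Sigma|\mathcal W_0|^{2/d}$ in terms of $g$.
\end{proof}

\end{document}
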